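# A Discontinuous Cramér–Rao Lower Bound for Point Based Image Registration without Correspondences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two planar images are to be registered from noisy localizations of the same points, without knowing which localization corresponds to which. We prove that, for a large field of view, the Cramér–Rao lower bound for this problem is a discontinuous function of the point density. Let $n$ be the mean number of points in an area $\sigma^2$, where $\sigma^2$ is the combined localization variance. Below a finite critical value $n_c\ge1/\pi$ the correspondences carry no information to leading order, and an estimator that does not know them attains the bound for known correspondences. At $n_c$ the effective number of points per area $\sigma^2$ drops by at least $1/\pi$. As $n\to\infty$ it tends to $\pi/48$, so adding points can make registration worse. The dense limit is derived for anisotropic, heteroscedastic errors, and bounds are given for locating a single molecule in the registered image.

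## I. Introduction

Single molecule microscopy produces lists of positions, and lists from different cameras or different times must be brought into one coordinate system. When a few well separated beads serve as control points (CPs), it is clear which bead is which. For that experiment Cohen, Kim and Ober [1] derived the Cramér–Rao lower bound (CRLB) with heteroscedastic errors in both images, extending [2], [3]. In their bound the variance added by registration falls as $1/K$ with the number $K$ of CPs.

This invites the use of very many CPs, and drift correction methods do use the molecules themselves [4], [5]. Once the spacing of the points is comparable with the localization error, however, the correspondences are lost. The likelihood becomes a sum over matchings [6], and the bound of [1] need no longer be attainable. This paper finds what replaces it.

Rigorous work on unknown correspondences has concentrated on two extremes. If the errors are much smaller than the spacing, almost all of the matching can be recovered [7]. If the distribution of a pair is fixed and the sample size grows, one has the broken sample problem [8], [9]. A large image at a fixed density belongs to neither case. Fan, Wee and Yang [10] analyse the posterior matching in this regime on the line, and ask whether phase transitions appear in dimension two and above.

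Statistical physics suggests that they do. Temkin et al. [11] study the inference of integer lattice currents from their divergence. From replica calculations and simulations they predict a Berezinskii–Kosterlitz–Thouless (BKT) transition at which a posterior variance jumps from $0$ to $1/\pi$, half the Nelson–Kosterlitz value [12]. A similar transition is predicted for diffusing particles in [13]. BKT transitions have been proved for lattice spin models [14] and for the reconstruction of a Gaussian free field from its fractional part [15]. Those results do not cover matchings, and they do not give the constant $1/\pi$.

We prove that planar registration has a transition at a finite density and that the jump is at least $1/\pi$. We also compute the dense limit exactly. The proof of the jump adapts the idea of Aru and Junnila [16] of recovering the gradient of a log-correlated field from its imaginary exponential. The dense phase is treated with the number–phase duality of quantum optics, which turns an impossibility statement into a decoding problem. We solve that problem with a multiscale decoder in the spirit of [17].

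Section II sets out the model. Section III gives the transition and Section IV the dense heteroscedastic limit. Section V applies both to the localization of a feature. The proofs are in the appendices.

## II. Formulation

A CP at $\xi\in\mathbb R^2$ is localized at $x=\xi+\epsilon_1$ in image 1 and at $y=T\xi+\epsilon_2$ in image 2, where $T\xi=A\xi+s$. The field of view $W$ is the square of side $R$ centred at the origin.

*Assumption I.* The CPs form a Poisson process of intensity $\lambda$ on $\mathbb R^2$. The errors are independent, with $\epsilon_i\sim N(0,\Omega_i)$. The matrices $\Omega_i$ are drawn independently for each CP and each image from laws $\pi_1,\pi_2$ with compact support in the positive definite matrices. The *data* are the two unordered sets of localizations that fall in $W$, each localization being reported with its covariance matrix.

*Assumption II.* $\Omega_i=\sigma_i^2I_2$ for $i=1,2$. In this case we write $\sigma^2=\sigma_1^2+\sigma_2^2$ and $n=\lambda\sigma^2$.

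Assumption I holds throughout. We express image 1 in the coordinates of image 2, so that the information is evaluated at $T=\mathrm{id}$. Nearby transformations are written $T=\mathrm{id}+v$ with $v(\xi)=s+B\xi/R$. These fields form a six-dimensional space $\mathcal V$ with norm $\|v\|_W^2=R^{-2}\int_W|v|^2$. The subspace $\mathcal V_0$ with $\operatorname{tr}B=0$ contains the translations, rotations and shears. We put $K=\lambda R^2$.

Below, $x$ and $y$ carry their covariance matrices, and $dx$ and $dy$ include integration against $\pi_1$ and $\pi_2$. Let $p_\xi(x)$ and $q_\xi(y)$ be the Gaussian error densities centred at $\xi$. The *pairs* $e=(x,y)$ form a Poisson process $N$ of intensity $\lambda k$. The kernel $k$ and its derivative in the direction $v$ are
$$k=\int p_\xi(x)q_\xi(y)\,d\xi,\qquad \dot k_v=\int p_\xi(x)\,v(\xi)\cdot\nabla_\xi q_\xi(y)\,d\xi .$$

Let $H=L^2(k\,dx\,dy)$, and let $I_r$ be the $r$-fold compensated Poisson integral. Write $\Delta_eF$ for the change in $F$ when the pair $e$ is added. We use the following facts [18]. Integrals of different orders are orthogonal, and
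$$\|I_r(h)\|^2=r!\,\lambda^r\|h^{\rm sym}\|^2,\qquad E[FI_r(h)]=\lambda^r\!\int h\,E[\Delta^rF]\,k^{\otimes r},\tag{1}$$
$$\operatorname{Var}F\le\lambda\!\int E(\Delta_eF)^2\,k,\qquad I_1(\phi)I_1(\phi')=I_2(\phi\otimes\phi')+I_1(\phi\phi')+\lambda\langle\phi,\phi'\rangle.\tag{2}$$
Here $\|\cdot\|$ is the $L^2$ norm, and $O(\cdot)$ and $o(\cdot)$ for random variables refer to this norm.

Call a pair *visible* if $x\in W$ or $y\in W$. The visible pairs, with their correspondences, have score $S_v=I_1(1_{\rm vis}\dot k_v/k)$. Let $P$ be conditional expectation given the data. The score of the data is $PS_v$ [19, §25.5], so the Fisher information is the quadratic form
$$J_R(v)=\|PS_v\|^2 .$$
The CRLB is its inverse. Under Assumption II,
$$S_v=\sigma^{-2}\sum_{x\in W}v(x)\cdot(y-x)+O(R^{1/2}),\tag{3}$$
where the sum is over pairs. With known correspondences the information is therefore $(1+o(1))K\|v\|_W^2/\sigma^2$, in agreement with [1].

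**Definition II.1.** For a square $B$ let $D_B=\sum_{x\in B}(y-x)$. Under Assumption II the *correspondence loss* is
$$\ell(n)=\lim_{R\to\infty}\ell_R,\qquad \ell_R=\frac{E|D_W-PD_W|^2}{2R^2}.$$

This is the analogue of the winding number variance in [11].

## III. CRLB for affine transformation parameters

**Theorem 1.** *Under Assumption II there are a positive function $\iota$ and a number $n_c\in[1/\pi,\infty)$ such that, for every translation $s$,*
$$\lim_{R\to\infty}R^{-2}J_R(s)=\iota(n)\,|s|^2/\sigma^4,$$
*and the following hold.*

*(a) If $n<n_c$, then $\iota(n)=n$. Moreover, $J_R(v)=(1+o(1))K\|v\|_W^2/\sigma^2$ for every $v\in\mathcal V$.*

*(b) If $n>n_c$, then $\iota(n)\le n-1/\pi$.*

*(c) $\iota(n)\to\pi/48$ as $n\to\infty$.*

*Proof.* Appendix A shows that $\ell$ exists, that $\iota=n-\ell$, and that the conclusion of (a) holds whenever $\ell=0$. Appendix B shows that
$$\ell(n)=0\quad\text{or}\quad\ell(n)\ge1/\pi .\tag{4}$$

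A process of higher intensity is the union of one of lower intensity and an independent remainder. Revealing the remainder, with its correspondences, can only reduce the mean conditional variance. Hence $\ell$ is nondecreasing.

Put $n_c=\inf\{n:\ell(n)>0\}$. Then (a) and (b) follow, and $n_c\ge1/\pi$ because $\ell(n)\le n$. Part (c) is a case of Theorem 2 below, and it gives $n_c<\infty$. Finally, superposing $m$ independent copies gives $\iota(mn)\le m\,\iota(n)$, so (c) implies $\iota>0$. ∎

At every density a positive fraction of the CPs have a neighbour within distance $\sigma$ and cannot be matched reliably. By (a), these ambiguities cost nothing below $n_c$. Appendix G shows that the bound in (a) is attained when the images are already aligned to within a bounded multiple of $\sigma$.

**Corollary 1.** *Let Assumption II hold with $n<n_c$, and let $T=\mathrm{id}+v_0$ with $v_0$ in a known ball of $\mathcal V$. There is an estimator $\hat v$, computed from the data alone, such that $\sqrt K(\hat v-v_0)/\sigma$ converges in law to the standard Gaussian on $\mathcal V$ as $R\to\infty$.*

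## IV. CRLB expressions for the dense heteroscedastic model

Define
$$\rho(\omega)^2=E e^{-\omega^T\Omega_1\omega}\;E e^{-\omega^T\Omega_2\omega},\qquad M=\frac1{(2\pi)^2}\int_{\mathbb R^2}\omega\omega^T\frac{\rho(\omega)^2}{1-\rho(\omega)^2}\,d\omega .$$

**Theorem 2.** *Fix $\pi_1,\pi_2$ and let $\lambda$ and $R$ tend to infinity, with no relation between them. Then*
$$J_R(v)=\int_Wv^TMv\,d\xi+o(R^2),\qquad v\in\mathcal V_0 .$$
*The information for the dilation $v(\xi)=\xi/R$ is at least $c\lambda R^2$. The correlation of its score with that of any nonzero $v\in\mathcal V_0$ tends to zero.*

The proof occupies Appendices C to F. To leading order, the CRLB is thus the inverse of $\int_Wv^TMv$ on $\mathcal V_0$, with the dilation known. Under Assumption II we have $\rho^2=e^{-\sigma^2|\omega|^2}$, and
$$M=\frac{I_2}{8\pi\sigma^4}\int_0^\infty\frac{t\,dt}{e^t-1}=\frac{\pi}{48\sigma^4}I_2 .$$

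The matrix $M$ has the form of the classical information for a delay between Gaussian signals of coherence $\rho$ [20], so its value can be guessed from a Gaussian approximation. The difficulty is that $R$ may grow arbitrarily faster than $\lambda$. One must then show that the discreteness of the points reveals nothing more at any scale. Appendix B shows that at low density it does reveal more.

## V. Feature localization

### A. General expressions

Suppose a feature, such as a single molecule, lies at $x_F\in W$ and is localized in image 1 only, independently of the CPs and with covariance $\Omega_F$. The information matrix for $(x_F,T)$ is block diagonal. Hence the CRLB $C_{FF}$ for its position in image 2 is $\Omega_F$ plus the CRLB for $v(x_F)$.

Let Assumption II hold, and put $r=|x_F|$ and $\kappa^2=R^2/12$. For $n<n_c$, Theorem 1 gives
$$C_{FF}=\Omega_F+\frac{\sigma^2}{K}\Big(1+\frac{r^2}{\kappa^2}\Big)I_2+o(K^{-1}).$$
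This is the expression obtained in [1] with known correspondences. As $n$ and $R$ tend to infinity, Theorem 2 gives instead
$$C_{FF}=\Omega_F+\frac{\sigma^2}{K_*}\Big[\Big(1+\frac{r^2}{\kappa^2}\Big)I_2-\frac{x_Fx_F^T}{2\kappa^2}\Big]+o(K_*^{-1}),\qquad K_*=\frac{\pi R^2}{48\sigma^2}.$$
The number of CPs no longer appears.

### B. A microscopy example

Take $\sigma_1=\sigma_2=20$ nm. Up to at least 397 CPs per µm², unmatched points are asymptotically as good as matched ones. In the limit of infinite density, the information on a translation equals that of about 82 matched points per µm². The translation CRLB is then $48/\pi^2\approx4.9$ times its value just below $n=1/\pi$. Discarding points does not help, because one cannot tell which points to discard from the other image.

## VI. Concluding remarks

Without correspondences, the $1/K$ law holds with its full constant up to a critical density. There it fails discontinuously, and the accuracy finally saturates at a level set by the number of resolution cells. Independent missed detections and background points can only reduce the information, so the lower bounds on variance remain valid in their presence.

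The discontinuity is proved for equal precisions and complete detection. We have not determined $n_c$, and the proof gives no useful numerical upper bound for it. The prediction of [11] suggests that the jump equals $1/\pi$; we have proved that it is at least this large.

## Appendix A

Here we show that $\ell$ exists and treat the case $\ell=0$. In Appendices A, B and G, Assumption II holds with $\sigma=1$, and constants may depend on the fixed $\lambda$. Auxiliary symbols are reused between appendices.

By (3) and the symmetry of the square, $R^{-2}J_R(s)=(\lambda-\ell_R)|s|^2+o(1)$.

For large $L$, tile the plane by squares $B_j$ of side $L+2\sqrt L$ and centre $c_j$. Let $B_j^\circ$ be the concentric square of side $L$, and let $N_j$ consist of the pairs with $x\in B_j$. Let $F_j$ be the conditional expectation of $D_{B_j^\circ}$ given the data in $B_j^\circ$, replaced by $0$ if its length exceeds $L^4$. The truncation changes it by $O(L^{-2})$.

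Call a pair *long* if $|y-x|>\sqrt L$. Let $\tilde F_j$ be $F_j$ computed after deleting the long pairs. It depends only on $N_j$, and it equals $F_j$ outside an event of probability $O(e^{-cL})$. The vectors
$$Z_j=D_{B_j}-\tilde F_j$$
are therefore independent and identically distributed. By symmetry they have mean zero and covariance $\tau^2I_2$. As $L\to\infty$,
$$\tau^2=(\ell_L+o(1))|B_j|,\qquad E|Z_j|^4\le CL^4 .$$

Sums over $j$ run over the blocks $B_j\subset W$. Put $F(v)=\sum_jv(c_j)\cdot F_j$, which is a function of the data. For $L\le R$ and $\|v\|_W\le1$,
$$\sum_{x\in W}v(x)\cdot(y-x)-F(v)=\sum_jv(c_j)\cdot Z_j+O\big(\sqrt{RL}+Re^{-cL}\big).\tag{5}$$
The first error comes from the boundary strip and from replacing $v(x)$ by $v(c_j)$. The second is the centred sum $\sum_jv(c_j)\cdot(F_j-\tilde F_j)$. Adding a pair changes at most two of its terms, each by $O(L^4)$. It changes none unless the pair is long or meets a square $B_j^\circ$ that is met by a long pair. The stated bound then follows from the variance inequality in (2).

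For constant $v$, (5) gives $\limsup_R\ell_R\le\ell_L+o(1)$. Letting $L\to\infty$ along a sequence that realizes the lower limit shows that $\ell$ exists.

If $\ell=0$, take $L=\sqrt R$ in (5) to get
$$F(v)=\sum_{x\in W}v(x)\cdot(y-x)+o(R).\tag{6}$$
By (3), $PS_v=S_v+o(R)$, which is the conclusion of Theorem 1(a).

## Appendix B

Here we prove (4). Suppose that $0<\ell<1/\pi$, and fix $b\in(2\pi\ell,2)$. Take $R=L^m$, where the constant $m$ is chosen below, and let $L\to\infty$. The constants $C$ do not depend on $m$.

Let $Z$ be the second component of $\sum_jZ_j$. Then $\|Z\|^2=(\ell+o(1))R^2$. By (5) and the definition of $\ell$, also $\|Z-PZ\|^2=(\ell+o(1))R^2$. Hence
$$\|PZ\|=o(R).\tag{7}$$
We construct a statistic that contradicts (7).

*Step 1: the statistic.* Identify $\mathbb R^2$ with $\mathbb C$. Let $z$ and $w$ lie in the discs of radius $R/100$ centred at $-R/10$ and $R/10$, respectively. Let $\chi$ be a smooth cutoff with values in $[0,1]$, equal to $1$ for $|x|\le1/4$ and to $0$ for $|x|\ge1/3$. Put
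$$a(x)=\chi(x/R)\operatorname{Arg}\frac{x-z}{x-w},\qquad d(x)=\min(|x-z|,|x-w|).$$
The function $a$ jumps by $2\pi$ across the segment $[z,w]$. Off the segment its gradient is a field $g$ that extends smoothly to $\mathbb C\setminus\{z,w\}$, with
$$|g(x)|\le|x-z|^{-1}+|x-w|^{-1}+C/R,\qquad|\nabla g|\le C/d^2 .$$
The distributional gradient of $a$ integrates to zero. Hence the second component of $\int g$ is $\pm2\pi\operatorname{Re}(w-z)$. It has a fixed sign and modulus at least $R$.

Write $d_j=d(c_j)$. Call $B_j$ a *core* block if $d_j\le L^5$, and an *outer* block otherwise. Put $g_j=g(c_j)$ for outer blocks and $g_j=0$ for core blocks. Define
$$U_j=\exp\Big(i\sum_{N_j}\big(a(y)-a(x)\big)-i\,g_j\cdot\tilde F_j\Big),\qquad U=\prod_jU_j,\qquad V_j=\frac{U_j}{EU_j}-1 .$$
The $U_j$ are independent. Unless a long pair meets $W$, the product $U$ equals
$$U^{\rm obs}=\prod_ye^{ia(y)}\prod_xe^{-ia(x)}\prod_je^{-ig_j\cdot F_j},$$
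which is a function of the data.

Let $x$ lie in an outer block. Modulo $2\pi$, the difference $a(y)-a(x)$ is within $C(L+|y-x|)^2/d_j^2$ of $g_j\cdot(y-x)$. This follows from Taylor's theorem if $|y-x|\le d_j/4$, and is trivial otherwise. Thus $U_j=1+ig_j\cdot Z_j+O(L^4/d_j^2)$, and
$$V_j=i\,g_j\cdot Z_j+O(L^4/d_j^2).\tag{8}$$
In particular $\|V_j\|\le CL/d_j$.

For a core block, the Poisson exponential formula gives
$$|EU_j|^{-2}=\exp\Big(\lambda\int_{x\in B_j}|e^{ia(y)}-e^{ia(x)}|^2\,k\Big),$$
and $|e^{ia(y)}-e^{ia(x)}|\le\min(2,C|y-x|/d(x))$. For blocks of both kinds we therefore have
$$1+\|V_j\|^2=|EU_j|^{-2}\le\exp\Big(C\int_{B_j}(1+d)^{-2}\Big).\tag{9}$$
It follows that $|EU|^{-1}\le R^C$. It also follows that the product of $|EU_j|^{-1}$ over any $O(L^8)$ blocks is at most $L^C$.

Let $G$ and $G^{\rm obs}$ be the averages of $U/EU$ and $U^{\rm obs}/EU$ over $z$ and $w$ in their discs. Then $\|G-G^{\rm obs}\|\le R^Ce^{-cL}\to0$.

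*Step 2: $\|G\|$ is bounded.* Let primes refer to a second choice $(z',w')$, and put
$$\Theta=\Big|\frac{E[U\bar U']}{EU\,E\bar U'}\Big| .$$
This is a product over blocks. Each factor is at most $1+\|V_j\|\|V_j'\|$, and also at most $|EU_j|^{-1}|EU'_j|^{-1}$.

Over the blocks that are outer for both choices, (8) bounds the logarithm of the product by
$$\tau^2\sum_j|g_j||g_j'|+CL^5\sum_j\big(d_j^{-3}+d_j'^{-3}\big).$$
The second term is $O(1)$. For the first, use $\tau^2/|B_j|\to\ell$, the bound on $|g|$, and
$$\int_W\frac{dx}{|x-z|\,|x-z'|}\le2\pi\log\frac R{|z-z'|}+C .$$
Since $|z-w'|$ and $|w-z'|$ are of order $R$, for large $L$ the first term is at most
$$b\log\frac R{|z-z'|}+b\log\frac R{|w-w'|}+C .$$

The remaining $O(L^8)$ blocks contribute a factor of at most $L^C$, by (9). Put $\delta=\min(|z-z'|,|w-w'|)$, and suppose that $\delta\ge L^{m_0}$ for a large constant $m_0$. In each of these blocks one of $\|V_j\|,\|V_j'\|$ is then at most $L^C$ and the other is at most $CL/\delta$, so their contribution is $O(1)$. Altogether,
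$$\Theta\le C\big(1+L^C1_{\{\delta<L^{m_0}\}}\big)\Big(\frac R{|z-z'|}\Big)^b\Big(\frac R{|w-w'|}\Big)^b .$$
As $b<2$, averaging gives $\|G\|^2\le C+CL^C(L^{m_0}/R)^{2-b}$. This is bounded if $m$ is large.

*Step 3: $G$ is correlated with $Z$.* By independence, $E[ZU]/EU=\sum_jE[Z_{j,2}V_j]$. The core blocks contribute $O(L^C)$. By (8) and a Riemann sum, the outer blocks contribute
$$i\,\frac{\tau^2}{|B_j|}\int g_2\,dx+O(L^C\log R).$$
For large $m$ it follows that $|E[ZG]|\ge(\ell-o(1))R$. On the other hand, (7) and Step 2 give
$$|E[ZG]|\le\|PZ\|\,\|G^{\rm obs}\|+\|Z\|\,\|G-G^{\rm obs}\|=o(R).$$
This contradiction proves (4).

## Appendix C

Here we solve the decoding problem needed for Theorem 2. Orient the edges $a$ of $\mathbb Z^2$. Let $\nabla$ be the lattice gradient and $\nabla^*$ its adjoint.

**Lemma 1.** *There is $\eta>0$ with the following property. Let the $\vartheta_a$ be independent with a common symmetric density on $[-1,1]$. Suppose that $E\vartheta_a^2\le\eta$, and that $\Pr(|\vartheta_a|\ge1/8)\le L_0^{-200}/4$ for some $L_0\ge1/\eta$. Then for every finitely supported $\psi$ there is a bounded, almost everywhere odd function $G$ of finitely many of the values $\nabla^*\vartheta(x)\bmod1$ such that*
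$$\|G-\langle\nabla\psi,\vartheta\rangle\|\le L_0^{-1}|\nabla\psi|_2 .$$

*Proof.* Let $b_0$ be the representative of $\nabla^*\vartheta\bmod1$ in $[-\frac12,\frac12)$, and let $L_{k+1}=L_k^{14}$. We construct fields
$$b_k=\nabla^*\vartheta^k+q_k,\qquad\vartheta^k=\vartheta+\delta_1+\dots+\delta_k,$$
with three properties.

1. Each value of $b_k$ is an odd function of $b_0$ within distance $L_k$. Each value of $b_k$, $q_k$ and $\delta_k$ is an odd function of $\vartheta$ within distance $L_k$.
2. The field $q_k$ is integer valued, $|q_k|\le L_k$, and $\Pr(q_k(x)\ne0)\le L_k^{-200}$.
3. For $k\ge1$, $|\delta_k|\le L_k$ and $E\delta_k(a)^2\le L_k^{-10}$.

These properties suffice. The field $\delta_i$ is centred and has dependence range $2L_i$, so $\|\langle\nabla\psi,\delta_i\rangle\|\le CL_i^{-4}|\nabla\psi|_2$. Also $\langle\psi,q_k\rangle\to0$ in $L^2$. We may therefore take $G=\langle\psi,b_k\rangle$ with $k$ large.

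The properties hold for $k=0$, because $q_0(x)=0$ if $|\vartheta_a|<1/8$ on the four edges at $x$. Assume them up to $k$, and write $L=L_k$.

*Tests.* Put $m=15$, $m'=2(m+m^2)^2+1$ and $r_i=L^{4+i/m'}$. For $0\le i<m'$, let $\zeta_i(x)$ equal $1$ for $|x|\le r_i$, equal $0$ for $|x|\ge r_{i+1}$, and be affine in $\log|x|$ in between. Then $w=\nabla\zeta_i$ satisfies $|w|_2^2\le C/\log L$ and $|w|_\infty\le CL^{-4}$. Call a site $x$ *loud* for a field $b$ if $|\langle\zeta_i(\cdot-x),b\rangle|>1/4$ for some $i$. This depends only on $b$ within distance $L^5$ of $x$.

The values of $\delta_l$ split into $CL_l^2$ classes of independent variables. Hölder's inequality gives
$$\log Ee^{t\langle w,\delta_l\rangle}\le Ct^2L_l^{-8}|w|_2^2\qquad\text{when }|t|L_l^3|w|_\infty\le c .$$
Likewise $\log Ee^{t\langle w,\vartheta\rangle}\le\eta t^2|w|_2^2$ when $|t||w|_\infty\le1$. Combine these bounds by Hölder's inequality, with exponent $2$ for $\vartheta$ and $2^{l+1}$ for $\delta_l$. For $|t|=10^5\log L$ and small $\eta$ we obtain
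$$\log Ee^{t\langle w,\vartheta^k\rangle}\le C\eta t^2|w|_2^2\le\log L .$$
Hence a given site is loud for $\nabla^*\vartheta^k$ with probability at most $L^{-3000}$.

*Construction.* A *spot* is a disc of radius $3L$. An *$r$-cluster* of a set is a maximal subset connected by steps of length at most $r$.

Let $\mathcal C$ be an $L^6$-cluster of the sites loud for $b_k$, with diameter at most $L^7$. An integer field $\hat q$ is a *candidate* for $\mathcal C$ if:

- $|\hat q|\le L$;
- its support lies within distance $L^6/4$ of $\mathcal C$ and is covered by $m$ spots;
- no site within distance $L^6/2$ of $\mathcal C$ is loud for $b_k-\hat q$.

For each $\mathcal C$ that has a candidate, choose one by an odd rule. For example, multiply $b_k$ by the sign of the first test in $\mathcal C$ that exceeds $1/4$ in modulus, take the first candidate in a fixed order, and multiply back. Subtract the chosen fields from $b_k$ and from $q_k$, and call the results $b_{k+1}$ and $q'$. The chosen fields have disjoint supports, so $|q'|\le2L$.

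Next consider each $2L^5$-cluster of $\operatorname{supp}q'$ that has diameter at most $L^6$ and on which $q'$ sums to zero. Write $q'$ on it as $\nabla^*$ of a flow, by routing each value along a fixed shortest path to the first site of the cluster. Let $\delta_{k+1}$ be the sum of these flows, and let $q_{k+1}$ be the rest of $q'$.

All these operations have range at most $L^8$, which gives property 1. We have $|\delta_{k+1}|\le CL^{13}$. Moreover, $\delta_{k+1}(a)=0$ unless some site within distance $L^8$ lies in $\operatorname{supp}q_k$ or is loud for $\nabla^*\vartheta^k$. That event has probability at most $CL^{-184}$, which gives property 3.

*The remaining error.* Call $x$ *good* if, within distance $L^9$ of $x$, no site is loud for $\nabla^*\vartheta^k$ and $\operatorname{supp}q_k$ is covered by $m$ spots. If the covering fails, there are 16 support points more than $3L$ apart, and the values of $q_k$ at such points are independent. So $x$ fails to be good with probability at most
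$$CL^{18-3000}+(CL^{18-200})^{16}\le L^{-2800}=L_{k+1}^{-200}.$$
It remains to show that $q_{k+1}(x)=0$ when $x$ is good. The argument involves only sites within distance $L^8$ of $x$.

Call the $2L^5$-clusters of $\operatorname{supp}q_k$ *groups*. There are at most $m$ of them, each of diameter at most $3mL^5$, and a test meets at most one. Every site loud for $b_k$ lies within distance $L^5$ of a group, and the loud sites attached to one group lie in a single cluster $\mathcal C$. Thus there are at most $m$ clusters, each of diameter less than $L^7$.

The restriction of $q_k$ to the groups attached to $\mathcal C$ is a candidate for $\mathcal C$. Indeed, once it is subtracted, the tests that meet those groups see only $\nabla^*\vartheta^k$. The other tests within distance $L^6/2$ of $\mathcal C$ are unchanged and were already at most $1/4$ in modulus.

So every cluster has a candidate. The one chosen affects only tests within distance $L^6/2$ of its own cluster, and these neighbourhoods are disjoint. Hence no site is loud for $b_{k+1}$, and every test of $q'$ has modulus at most $1/2$.

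The support of $q'$ is covered by $m+m^2$ spots. Let $\Gamma$ be one of its $2L^5$-clusters; its diameter is less than $L^6$. The distances between points of $\Gamma$ lie in $(m+m^2)^2$ intervals of length $12L$. Each of these meets at most two of the intervals $(r_i,r_{i+1})$, so some $(r_i,r_{i+1})$ contains no such distance.

Since $2r_i<r_{i+1}$, being within distance $r_i$ is an equivalence relation on $\Gamma$. The test $\zeta_i$ centred at a point of $\Gamma$ returns the sum of $q'$ over the class of that point. This is an integer of modulus at most $1/2$, so it is zero. Therefore $q'$ sums to zero on $\Gamma$, and $\Gamma$ is removed in the construction. ∎

## Appendix D

Here we deduce that the margins of a Poisson table hide its circulation.

Let $Q_j$, $j\in\mathbb Z^2$, be the unit square centred at $j$. Let $e=(j,a)$ range over the incidences of a square with one of its sides. For a finitely supported function $\psi$ on the corners, let $\Phi_{ja}$ be the increment of $\psi$ along $a$, traversed anticlockwise around $Q_j$. Both margins, $\sum_a\Phi_{ja}$ and $\sum_j\Phi_{ja}$, vanish.

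**Lemma 2.** *Let the $n_e$ be independent Poisson variables of mean $\mu$, and let $\mathcal M$ be generated by their margins. For large $\mu$,*
$$\Big\|E\Big[\sum_e\Phi_e\Big(n_e-\mu-\frac{(n_e-\mu)^2-n_e}{2\mu}\Big)\,\Big|\,\mathcal M\Big]\Big\|\le C\mu^{-1/2}|\Phi|_2 .$$

*Proof.* Let $p$ be the Poisson mass function, and put $\Psi(\theta)=\sum_n\sqrt{p(n)}\,e^{in\theta}$. Let the $\theta_e$ be independent with the even density $|\Psi|^2/2\pi$ on $[-\pi,\pi)$. We first show that
$$E\theta_e^{2l}\le C_l\mu^{-l}\quad\text{for every }l.\tag{10}$$
By Parseval's identity, it suffices to bound the squared $\ell^2$ norm of the $l$th difference of $\sqrt p$ by $C_l\mu^{-l}$. Write $\sqrt p=e^h$, with $2h(t)=t\log\mu-\mu-\log\Gamma(t+1)$. For $|t-\mu|\le\mu/2+l$ we have $|h'|\le C(1+|t-\mu|)/\mu$, and $|h^{(i)}|\le C_i\mu^{-i/2}$ for $i\ge2$. Hence
$$|(e^h)^{(l)}|\le C_l\,\mu^{-l/2}\big(1+|t-\mu|/\sqrt\mu\big)^l\,e^h .$$
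The other values of $t$ carry exponentially small mass, so the Poisson moment bounds give (10).

Work with a finite set of incidences, large enough for all the functions used below, and condition on the counts outside it. For a bounded real odd function $G(\theta)$, define $T_G(n)$ for nonnegative tables $n$ by
$$T_G(n)\prod_e\sqrt{p(n_e)}=\text{the }n\text{th Fourier coefficient of }\ iG(\theta)\prod_e\Psi(\theta_e).$$
The map $G\mapsto T_G$ is linear, and Parseval's identity gives $\|T_G\|\le\|G(\theta)\|$.

Suppose that $G$ is invariant under all the shifts $\theta_{ja}\mapsto\theta_{ja}+t_j+t_a$ modulo $2\pi$. The Fourier coefficients $\gamma$ of $iG$ are then real, odd, and supported on tables with zero margins. Let $\mathcal F$ be the set of nonnegative tables with given margins, and write $p$ also for the product law. By antisymmetry,
$$E[T_G1_{\mathcal F}]=\sum_{n,n'\in\mathcal F}\gamma(n-n')\sqrt{p(n)p(n')}=0 .$$
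Thus $E[T_G\mid\mathcal M]=0$.

For an oriented side $a$ with $Q_j$ on its left and $Q_{j'}$ on its right, put $\vartheta_a=(\theta_{ja}-\theta_{j'a})/2\pi$. Then $\sum_e\Phi_e\theta_e=2\pi\langle\nabla\psi,\vartheta\rangle$, and $\nabla^*\vartheta\bmod1$ is invariant under the shifts. By (10), Lemma 1 applies with $L_0=\mu^2$. Also, the variables $\theta_e-\sin\theta_e$ are independent and centred, with norm $O(\mu^{-3/2})$. So there is an invariant $G$ with
$$\|G-G_1\|\le C\mu^{-3/2}|\Phi|_2,\qquad G_1=\sum_e\Phi_e\sin\theta_e .$$
It follows that $\|E[T_{G_1}\mid\mathcal M]\|\le C\mu^{-3/2}|\Phi|_2$.

Direct calculation gives
$$2\mu T_{G_1}=\sum_e\Phi_e\,\mu\Big(\sqrt{\frac{n_e}\mu}-\sqrt{\frac\mu{n_e+1}}\Big).$$
The coefficient of $\Phi_e$ is centred. By Taylor expansion, it differs from the coefficient in the lemma by $O(\mu^{-1/2})$. These differences are independent and centred, so the lemma follows. ∎

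## Appendix E

Here we show that, given the data, the score for $v\in\mathcal V_0$ may be replaced by a second order integral. Constants no longer depend on $\lambda$. Write $X\equiv X'$ if $X-X'$ has conditional mean zero given the two unordered sets of localizations in the whole plane. This implies $PX=PX'$.

*Step 1: exchanging partners.* Let $u(x,y)$ be an integrable function whose two marginals vanish, and let $w(x,y)$ be a probability density. Put
$$m(e,e')=u(x,y')w(x',y)-u(x,y)w(x',y'),\qquad h_u=m/(k\otimes k).$$
Assume that $u/k\in H$ and $h_u\in H\otimes H$.

Let $F$ be a bounded function of the two unordered sets. The mean of $F$ after adding $e$ and $e'$ is unchanged when $y$ and $y'$ are exchanged, so it integrates to zero against $m$. Moreover, $\int m\,de'=-u$ and $\int m\,de=0$. Therefore $\int m\,E[\Delta^2F]=\int u\,E[\Delta F]$. The same identity holds with $\Delta_{e''}F$ in place of $F$. By (1), for every $\phi\in H\cap L^1(k)$,
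$$I_1(u/k)\equiv\lambda^{-1}I_2(h_u),\qquad I_2\big((u/k)\otimes\phi\big)\equiv\lambda^{-1}I_3(h_u\otimes\phi).\tag{11}$$
If $\phi=f(x)+g(y)$ with $f$ and $g$ bounded, expanding the product gives
$$\langle h_u,\phi\otimes\phi\rangle=\int u(x,y)f(x)g(y).\tag{12}$$

*Step 2: cutting off the field.* Let $\|v\|_W\le1$ and $R'=R+\log\lambda$. Cutting off the quadratic stream function of $v$ gives a smooth field $\tilde v=(\partial_2\psi,-\partial_1\psi)$ with these properties: $\tilde v=v$ for $|\xi|\le R'$, $\psi=0$ for $|\xi|\ge2R'$, and $|\tilde v|\le C(1+|\xi|/R)$. By the Cauchy–Schwarz inequality,
$$\lambda\int_{\rm vis}\frac{(\dot k_v-\dot k_{\tilde v})^2}{k}\le C\lambda\int_{|\xi|>R'}(1+|\xi|/R)^2e^{-c\operatorname{dist}(\xi,W)^2}d\xi\to0 .$$
The invisible pairs are independent of the data, so $PS_v=PI_1(\dot k_{\tilde v}/k)+o(1)$.

*Step 3: splitting the score.* Let $\alpha_j(x)$ be the indicator of $Q_j$. Let $\alpha_a(x)$ and $\beta_a(y)$ be the indicators of the unit square centred at the midpoint of the side $a$. With $\nu_j$ the outward normal of $Q_j$, the flux $\Phi_{ja}=\int_a\tilde v\cdot\nu_j$ has the form used in Appendix D. Define
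$$u_j=\int_{Q_j}p_\xi\otimes(\tilde v\cdot\nabla_\xi q_\xi)\,d\xi-\sum_a\alpha_a\otimes\int_a(\tilde v\cdot\nu_j)(q_\xi-\beta_a)\,d\xi-\sum_a\Phi_{ja}\,\alpha_j\otimes\beta_a ,$$
where $a$ runs over the sides of $Q_j$. Both marginals of $u_j$ vanish, by the divergence theorem. The middle terms cancel between neighbouring squares, so
$$\dot k_{\tilde v}=\sum_ju_j+\sum_{j,a}\Phi_{ja}\,\alpha_j\otimes\beta_a .\tag{13}$$
To each $u_j$ we apply (11), with $w$ the indicator of $Q_j\times Q_j$.

For the second sum, choose $c_0>0$ with $c_0\sum_{j,a}\alpha_j\otimes\beta_a\le k$. Put $\mu=c_0\lambda$ and $\phi_{ja}=(\alpha_j\otimes\beta_a)/k$. Independently assign each pair to the class $(j,a)$ with probability $c_0\phi_{ja}$, and otherwise leave it unassigned. The class sizes $n_{ja}$ are independent Poisson variables of mean $\mu$.

Within a class, $x$ and $y$ are independent, with densities $\alpha_j$ and $\beta_a$. Hence the two unordered sets depend on the table $(n_{ja})$ only through its margins. Also,
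$$E[n_{ja}-\mu\mid N]=c_0I_1(\phi_{ja}),\qquad E[(n_{ja}-\mu)^2-n_{ja}\mid N]=c_0^2I_2(\phi_{ja}^{\otimes2}).$$
We may therefore apply Lemma 2. Its error is $o(R)$, since $|\Phi|_2\le CR(1+\log\lambda)^2$. We obtain
$$PS_v=\lambda^{-1}PI_2\Big(\sum_jh_j\Big)+o(R),\qquad h_j=h_{u_j}^{\rm sym}+\frac12\sum_a\Phi_{ja}\phi_{ja}^{\otimes2}.$$

*Step 4: localizing.* Let $d_j(e,e')$ be the sum of the distances from $j$ to the four positions. The Gaussian densities satisfy
$$|u_j|\le C\sup_{Q_j}|\tilde v|\;p_j(x)q_j(y)\,e^{C(|x-j|+|y-j|)},\qquad k\ge c\,p_j(x)q_j(y)\,e^{-C(|x-j|+|y-j|)},$$
and $w\le Cp_j\otimes q_j$. These give the first of the two bounds
$$\|e^{2d_j}h_j\|\le C\sup_{Q_j}|\tilde v|,\qquad\Big\|\sum_jf_j\Big\|^2\le C\sum_j\|e^{d_j}f_j\|^2 .\tag{14}$$
The second holds for arbitrary kernels $f_j$, by the Cauchy–Schwarz inequality.

Under $P$, a kernel may be restricted to visible pairs, where $d_j\ge\operatorname{dist}(j,W)$. By (14), the terms with $j\notin W$ then contribute $O(R^{1/2})$. For $j\in W$, the kernel $h_j$ is linear in the field on $Q_j$. Replacing that field by the constant $v(j)$ costs $O(1)$ in total.

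Let $h^1,h^2$ be the kernel $h_0$ for the two constant unit fields, and let $\tau_j$ denote translation by $j$. We have shown that
$$PS_v=\lambda^{-1}PI_2(h_v)+o(R),\qquad h_v=\sum_{j\in W}\sum_{i=1}^2v_i(j)\,\tau_jh^i .\tag{15}$$
The kernels $h^i$ depend on neither $\lambda$ nor $R$.

## Appendix F

Here we evaluate (15) and complete the proof of Theorem 2.

*Step 1: a decomposition of $H$.* Call a function *local* if it is bounded and has bounded support. Let $\mathcal A$ consist of the functions $f(x)+g(y)$ with $f$ and $g$ local. Let $\mathcal Z$ consist of the local $\phi$ for which both marginals of $\phi k$ vanish. These spaces are orthogonal, and we claim that their sum is dense in $H$.

Suppose that $\phi\perp\mathcal Z$. Testing against $f_1(x)g_1(y)/k$, with $f_1$ and $g_1$ local and of integral zero, shows that $\phi=f(x)+g(y)$ for some locally square integrable $f$ and $g$. For a shift $t$,
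$$f(x+t)-f(x)=\phi(x+t,y)-\phi(x,y).$$
Averaging the square over $|y-x|\le1$ shows that $\tau_tf-f\in L^2$. The same holds for $g$, so $\phi-\tau_t\phi\in\bar{\mathcal A}$. As $|t|\to\infty$, $\tau_t\phi$ tends weakly to zero. Hence $\phi\in\bar{\mathcal A}$, which proves the claim.

Let $\Pi$ be the orthogonal projection onto $\bar{\mathcal A}$.

*Step 2: the score of the data.* We show that
$$PS_v=\lambda^{-1}I_2\big((\Pi\otimes\Pi)h_v\big)+o(R).\tag{16}$$
For bounded weights $w_j$ supported in $W$, write $h[w]=\sum_jw_j\tau_jh$. It suffices to show, for $h=h^i$, that $\lambda^{-1}PI_2(h[w])$ and $\lambda^{-1}I_2((\Pi\otimes\Pi)h[w])$ differ by $o(R)$. Both are bounded linear functions of $h[w]$, uniformly in $\lambda$. By (14) we may therefore assume that $h=\phi\otimes\phi'$ with local factors.

If $\phi$ is local or lies in $\mathcal A+\mathcal Z$, its translates have bounded overlap. In that case
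$$\|(\phi\otimes\phi'')[w]\|\le C_\phi R\,\|\phi''\|\quad\text{for all }\phi''\in H,$$
and likewise with the factors reversed. We may thus approximate first one factor and then the other by elements of $\mathcal A+\mathcal Z$. Two cases remain.

If one factor lies in $\mathcal Z$, then $(\Pi\otimes\Pi)h=0$. The second identity in (11), with a local auxiliary density, gives $\lambda^{-1}PI_2(h[w])=O(\lambda^{-1/2}R)$.

If both factors lie in $\mathcal A$, then $(\Pi\otimes\Pi)h=h$. For all but $O(R)$ indices $j$, the product $I_1(\tau_j\phi)I_1(\tau_j\phi')$ is a function of the data. The exceptional indices contribute $O(R^{1/2})$. The first order terms in the product formula (2) contribute $O(\lambda^{-1/2}R)$. This proves (16).

*Step 3: the norm.* Regard kernels as operators on $H$, so that their norm is the Hilbert–Schmidt norm. Let $1_j$ be multiplication by the indicator of $x\in Q_j$, and put $\mathsf w=\sum_jw_j1_j$. For $w_j=v_i(j)1_{\{j\in W\}}$, the quantity
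$$\varepsilon_R(l)=R^{-2}\sum_j|w_{j+l}-w_j|^2$$
is uniformly bounded and tends to zero for each $l$.

By (14), $\mathsf H^i=\sum_j\tau_jh^i$ is a bounded symmetric operator with $\|\mathsf H^i1_0\|<\infty$. By (14) and dominated convergence, $\|h^i[w]-\mathsf H^i\mathsf w\|=o(R)$. Similarly,
$$\|\Pi\mathsf H^i\mathsf w-\mathsf w\Pi\mathsf H^i\|^2=R^2\sum_l\varepsilon_R(l)\,\|1_l\Pi\mathsf H^i1_0\|^2=o(R^2).$$
Put $\mathsf G_s=\sum_is_i\Pi\mathsf H^i\Pi$. Then (1) and (16) give
$$J_R(v)=2\sum_{j\in W}\|1_0\mathsf G_{v(j)}\|^2+o(R^2).\tag{17}$$

For $\phi=f+g\in\mathcal A$, combining (12), (13) and the vanishing margins of $\Phi$ gives
$$\langle\phi,\mathsf G_s\phi\rangle=\int\dot k_s(x,y)f(x)g(y).$$
Thus $\mathsf G_s$ commutes with all translations. Take Fourier transforms in position. Let $f_0(\omega)$ be the component of $\hat f(\omega,\cdot)\in L^2(\pi_1)$ along the unit vector proportional to $e^{-\omega^T\Omega\omega/2}$, and define $g_0$ in the same way. Then
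$$\|\phi\|^2=\frac1{(2\pi)^2}\int\Big(\|\hat f\|^2+\|\hat g\|^2+2\rho\operatorname{Re}(\bar f_0g_0)\Big)d\omega,$$
$$\langle\phi,\mathsf G_s\phi\rangle=\frac1{(2\pi)^2}\int\rho\,(s\cdot\omega)\operatorname{Re}(i\bar f_0g_0)\,d\omega .$$
At frequency $\omega$, the eigenvalues of the second form relative to the first are zero, apart from
$$\pm\frac{\rho\,(s\cdot\omega)}{2\sqrt{1-\rho^2}} .$$
By Plancherel's theorem, $\|1_0\mathsf G_s\|^2$ is $(2\pi)^{-2}$ times the integral of the sum of their squares. Hence $2\|1_0\mathsf G_s\|^2=s^TMs$, and (17) is the first assertion of Theorem 2.

*Step 4: the dilation.* Let $S$ be the score $S_v$ for $v(\xi)=\xi/R$. Take a smooth $\chi$, supported inside the centred unit square, with $\int\chi=1$. The statistic
$$F=\sum_y\chi(y/R)-\sum_x\chi(x/R)$$
has $\|F\|^2\le C\lambda$ and $E[FS]=-2\lambda R$. Thus $\|PS\|^2\ge c\lambda R^2$.

The variable $S$ is a first order integral of norm $O(\sqrt\lambda R)$. For $v\in\mathcal V_0$, (16) and orthogonality therefore give
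$$E[PS\cdot PS_v]=E[S\cdot PS_v]=o(\sqrt\lambda R^2).$$
Since $M$ is positive definite, the correlation tends to zero. ∎

## Appendix G

Here we prove Corollary 1. Given $x$, the point $y$ is Gaussian with mean $x+v_0(x)$ and covariance $\Sigma=I_2+O(1/R)$. Let $W'$ be the centred square of side $R-\sqrt R$.

Let $\gamma=\gamma_0*\gamma_0$, where $\gamma_0\ne0$ is smooth, even, compactly supported and of integral zero. Let $u$ maximize, over the known ball, the cross-correlation
$$Q(v)=R^{-2}\sum_{x\in W'}\sum_y\gamma\big(y-x-v(x)\big),$$
in which $x$ and $y$ run separately over the two images. Localizations of different CPs contribute zero to the mean. Hence
$$EQ(v)=\lambda R^{-2}\int_{W'}\Gamma\big(v_0(x)-v(x)\big)\,dx,$$
where $\Gamma$ is $\gamma$ convolved with $N(0,\Sigma)$.

Since $\hat\Gamma\ge0$, we have $EQ(v_0)-EQ(v)\ge c\|v-v_0\|_W^2$ on the ball. By (2), each derivative of $Q$ has variance $O(R^{-2})$, uniformly on the ball. The Sobolev inequality then gives $\sup|\nabla(Q-EQ)|=O_P(1/R)$, and so $u-v_0=O_P(1/R)$.

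We now use Le Cam's one-step construction [19, §5.7]. Round $u$ to a grid of mesh $1/R$, and apply $(\mathrm{id}+u)^{-1}$ to image 2. From the result compute the statistics $F(v)$ of (6) on $W'$. Define $\hat v$ by
$$K\langle v,\hat v-u\rangle_W=F(v)\quad\text{for all }v\in\mathcal V .$$

Because of the rounding, it suffices to treat deterministic $u=v_0+O(1/R)$. For the transformed pairs with $|x|\le2R$, the conditional means and covariances differ by $O(1/R)$ from those of the model with $T=\mathrm{id}$. There are $O(R^2)$ such pairs on average, so the $\chi^2$ divergence from that model is bounded. The other pairs reach $W$ with vanishing probability.

By contiguity, (6) holds for the transformed pairs with error $o_P(R)$. Their displacements are $(I_2+O(1/R))(y-x-u(x))$, and therefore
$$K\langle v,\hat v-v_0\rangle_W=\sum_{x\in W'}v(x)\cdot\big(y-x-v_0(x)\big)+o_P(R).$$
Given the positions $x$, the sum is a centred Gaussian variable with variance $(1+o_P(1))K\|v\|_W^2$. The corollary follows. ∎
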